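\documentclass[leqno,12pt,a4paper]{article}
\usepackage{amsmath, amssymb, amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{remark}{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\qf}[1]{\langle #1\rangle}
\def\sn{\smallskip\noindent}

\title{Real and rational lengths of sums of squares}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A rational function over $\Q$ which is a sum of $m\ge 3$ squares of real
rational functions is shown to be a sum of fewer than $3m$ squares over $\Q$,
whatever the number of variables.
If $m\ge 4$ is a power of $2$, then $2m$ squares suffice, and this is best possible.
The same bounds hold in every field containing a real number field.
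\end{abstract}

\section{Introduction}
Let $f\in\Q(x_1,\dots,x_n)$ be a rational function which takes no negative value on $\R^n$.
By E.~Artin \cite{Artin}, it is a sum of squares both in $\R(x_1,\dots,x_n)$ and in
$\Q(x_1,\dots,x_n)$.
The least numbers of squares needed are its {\it real length} and its {\it rational length}.
For $n=0$ they are at most $1$ and $4$, by Lagrange's theorem.
For $n=1$ they are at most $2$ and $5$, by Y.~Pourchet \cite{Pourchet}.

This note is concerned with the descent problem in an arbitrary number of variables:
{\it is the rational length bounded in terms of the real length alone?}
A shortest real representation of $f$ can be defined over a real number field,
but the degree of that field is not under control and it need not be totally real.
Hence one cannot simply take traces.
We answer the question affirmatively, for all fields containing a real number field.
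Here a number field $k$ is called {\it real} if it has a real place.
For such a place $v$, we write $k_v$ for the real closure of $k$ at $v$,
that is, the field of algebraic numbers in the completion.

\begin{theorem}\label{thm:main}
Let $k$ be a real number field, $m$ a positive integer,
and $M$ the least power of $2$ with $M\ge\max(m,4)$.

\sn
$\mathrm{(i)}$ Let $F$ be any field containing $k$, and $f\in F$.
If $f$ is a sum of $m$ squares in $F\otimes_k k_v$ for every real place $v$,
then $f$ is a sum of $m+M$ squares in $F$.

\sn
$\mathrm{(ii)}$ For some $n$, there is a polynomial in $k[x_1,\dots,x_n]$
which is a sum of $m$ squares in every $k_v(x_1,\dots,x_n)$,
but not a sum of fewer than $2m$ squares in $k(x_1,\dots,x_n)$.

\sn
$\mathrm{(iii)}$ The polynomials $(1+x^2)(1+7y^2)$ and $(1+x^2)(1+7y^2)+z^2$
have real lengths $2$ and $3$, and rational lengths $6$ and $7$, respectively.
\end{theorem}

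Let $\Lambda(m)$ be the supremum of the rational lengths of the functions of
real length at most $m$, in any number of variables.
The theorem gives
$$
2m\le \Lambda(m)\le m+M,\qquad
\Lambda(2)=6,\quad \Lambda(3)=7,\quad \Lambda(2^r)=2^{r+1}\quad(r\ge2).
$$
For the {\it level}, that is, the length of $-1$, we obtain the sharp bound for every real level $\ge2$.

\begin{corollary}\label{cor:level}
Let $k$ be a real number field and $s\ge2$ a power of $2$.
If $F$ is a field containing $k$ and every $F\otimes_k k_v$ has level at most $s$,
then $F$ has level at most $2s$.
Equality occurs for some function field $F$ over $k$.
\end{corollary}

The earlier bounds known to us depend either on the dimension or on the field of coefficients.
Let $X$ be a geometrically integral variety of dimension $d$ over $k$.
A.~Pfister \cite{Pfister} proved that every sum of squares in $k_v(X)$ is a sum of $2^d$ squares.
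Over $k$ itself, $2^{d+1}$ squares suffice if $d\ge2$.
This is due to J.-L.~Colliot-Th\'el\`ene and U.~Jannsen \cite{CTJ}, \cite{Jannsen},
and their proof rests on the Milnor conjecture and on the higher dimensional version of
K.~Kato's Hasse principle \cite{Kato}.
For $d=1$, O.~Benoist \cite{Benoist} obtained the optimal bound $5$.
The case $m=2^d$ of Theorem~\ref{thm:main}~(i), together with Pfister's theorem,
recovers the bound $2^{d+1}$ without any Galois cohomology.
In the other direction, C.~Hillar \cite{Hillar}, R.~Quarez \cite{Quarez} and
C.~Scheiderer \cite{Scheiderer} descend sums of $m$ squares from a {\it totally real} field $K$.
They need no denominators, but their bounds grow with $[K:\Q]$.

\begin{remark}
We do not determine $\Lambda(m)$ when $m\ge5$ is not a power of $2$.
For these $m$ our two bounds differ by a factor smaller than $3/2$.
\end{remark}

Section~\ref{sec:lengths} extends the notion of length to quadratic forms
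and lists the classical theorems that we use.
The proofs of Theorem~\ref{thm:main} and Corollary~\ref{cor:level} occupy Section~\ref{sec:proof}.

All fields have characteristic $0$ and all quadratic forms are nondegenerate.
We write $N\qf{1}$ for the form given by the sum of $N$ squares,
and $q\subset\varphi$ if $q$ is isometric to a subform of $\varphi$.
For a form $\varphi$ over a field $E$, we denote by $G_E(\varphi)$ the group of
$c\in E^\times$ such that $c\varphi\simeq\varphi$.

\section{Lengths}\label{sec:lengths}
Let $k$ be a real number field and $F$ a field containing $k$.
For a real place $v$ of $k$, put $F_v=F\otimes_k k_v$.
This ring is the union of the rings $F\otimes_k k'$,
where $k'$ runs through the finite extensions of $k$ in $k_v$.
Each $F\otimes_k k'$ is a finite product of finite field extensions of $F$.

\begin{definition}
Let $q$ be a quadratic form over $F$ and $A$ an $F$-algebra.
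The {\it length} $\ell_A(q)$ is the least $N$ such that $q$ is a sum of $N$ squares of
linear forms with coefficients in $A$, and is $\infty$ if there is no such $N$.
The {\it real length} of $q$ is
$$
\ell_\infty(q)=\max_{v\ \mathrm{real}}\ \ell_{F_v}(q).
$$
\end{definition}

The length of $\qf{f}$ is the length of $f\in F^\times$ as a sum of squares.
We have $\ell_F(q)\le N$ if and only if $q\subset N\qf{1}$.
Passing to a residue field of $F_v$, we also see that $\dim q\le\ell_\infty(q)$.

Besides Witt cancellation, the proofs use the following results.
In (a)--(c), $E$ is a field and $\varphi$ is a form over $E$.

\sn
(a) {\it Pfister forms} (\cite{Lam}, Chap.~X, Sect.~1; Chap.~XI, Sect.~2).
If $\varphi$ is a Pfister form, then $G_E(\varphi)$ is the set of nonzero values of $\varphi$,
and $\varphi$ is hyperbolic as soon as it is isotropic.
The level of a field is infinite or a power of $2$.

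\sn
(b) {\it Scharlau's norm principle} (\cite{Lam}, Chap.~VII, Sect.~4).
For a finite extension $E'/E$, the norm maps $G_{E'}(\varphi)$ into $G_E(\varphi)$.

\sn
(c) {\it The theorems of Cassels and Pfister}
(\cite{Cassels}; \cite{Lam}, Chap.~IX, Sect.~2; Chap.~X, Sect.~4).
Assume that $\varphi$ is anisotropic, and let $q$ be a form over $E$.
If $\varphi$ represents $q(T)$ over $E(T)$, where $T$ is a system of $\dim q$ variables,
then $q\subset\varphi$.
If $\varphi\neq0$ becomes hyperbolic over the function field of the quadric $q=0$,
where $\dim q\ge3$, then $q$ is similar to a subform of $\varphi$.
If $E$ is formally real, $f\in E$, and $f+z^2$ is a sum of $N+1$ squares in $E(z)$,
then $f$ is a sum of $N$ squares in $E$.

\sn
(d) {\it Springer's theorem} (\cite{Lam}, Chap.~VI, Sect.~1).
If $\varphi_0$ and $\varphi_1$ are anisotropic over a field $E$,
then $\varphi_0\perp t\varphi_1$ is anisotropic over $E((t))$.

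\sn
(e) {\it Siegel's theorem} \cite{Siegel}.
A totally positive element of a number field is a sum of four squares.

\sn
(f) {\it Harder's theorem} (\cite{Scharlau}, Chap.~6, Sect.~3).
A unimodular quadratic lattice over $\Q[x]$ is extended from a form over $\Q$.

\begin{remark}
Suppose that $F=k(X)$ with $X$ geometrically integral, so that $F_v=k_v(X)$.
A representation of $f\in F$ by $m$ squares in $\R(X)$, formed at the place $v$,
involves finitely many real coefficients.
They are subject to polynomial equations over $k$ and to the nonvanishing of a denominator.
By Tarski's principle these conditions can be satisfied in $k_v$.
Thus the definition above agrees with the one in the introduction.
\end{remark}

\section{Proof of the Theorem}\label{sec:proof}
We begin with the assertion (i).
The point is to take norms of constants rather than traces of the given squares.
A single real embedding is enough to make such a norm negative,
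regardless of the degree of the field.

\begin{lemma}\label{lem:norm}
Let $E$ be a field containing $k$, and $\varphi$ a form over $E$.
Assume that for each real place $v$ there is a finite extension $k'_v$ of $k$ in $k_v$
such that $\varphi$ is hyperbolic over every factor of $E\otimes_k k'_v$.
Then there is a totally positive $e\in k^\times$ with $-e\in G_E(\varphi)$.
\end{lemma}

\begin{proof}
Fix $v$.
The inclusion $k'_v\subset k_v$ defines a real place $w$ of $k'_v$ above $v$.
By weak approximation, choose $a\in (k'_v)^\times$ negative at $w$ and
positive at all other real places of $k'_v$.
Put $c_v=N_{k'_v/k}(a)$.
A pair of complex conjugate embeddings contributes a positive factor to this norm.
Hence $c_v$ is negative at $v$ and positive at all other real places of $k$.

Write $E\otimes_k k'_v=\prod_j E_j$ as a product of fields, and let $a_j\in E_j^\times$ be the image of $a$.
As $\varphi$ is hyperbolic over $E_j$, we have $a_j\in G_{E_j}(\varphi)$.
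By (b),
$$
c_v=\prod_j N_{E_j/E}(a_j)\in G_E(\varphi).
$$
The element $e=-\prod_v c_v$ has the required properties.
\end{proof}

The next lemma, applied to $q=\qf{f}$, gives the assertion (i).
The device of adding squares of new variables and cancelling them afterwards
goes back to Cassels \cite{Cassels}.

\begin{lemma}\label{lem:forms}
If $q$ is a nonzero form over $F$ with $\ell_\infty(q)\le m$, then $\ell_F(q)\le m+M$.
\end{lemma}

\begin{proof}
Put $q'=q\perp(M-m)\qf{1}$. Then $\dim q'\le\ell_\infty(q')\le M$.
Let $T$ be a system of $\dim q'$ variables, $E=F(T)$, and $g=q'(T)\in E^\times$.
Consider the Pfister form
$$
\varphi=M\qf{1}\otimes\qf{1,-g}
$$
over $E$.
For each real place $v$, the element $g$ is a sum of $M$ squares in $E\otimes_k k'_v$
for some finite extension $k'_v$ of $k$ in $k_v$.
Over each factor of this ring $\varphi$ is isotropic, and so hyperbolic by (a).
Lemma~\ref{lem:norm} gives a totally positive $e\in k^\times$ with $-e\in G_E(\varphi)$.

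Since $M\ge4$, the form $M\qf{1}$ represents $e$ by (e).
By (a), we get $e\in G_E(M\qf{1})\subset G_E(\varphi)$.
Therefore $-1\in G_E(\varphi)$, so that $\varphi\perp\varphi$ is hyperbolic.
This means that $2M\qf{1}\simeq 2M\qf{g}$.
In particular, $2M\qf{1}$ represents $q'(T)$ over $F(T)$.

If $2M\qf{1}$ is anisotropic over $F$, then $q'\subset 2M\qf{1}$ by (c).
Otherwise it is hyperbolic by (a), and then it contains every form of dimension at most $M$.
In both cases
$$
q\perp(M-m)\qf{1}\subset 2M\qf{1}.
$$
Witt cancellation yields $q\subset(M+m)\qf{1}$.
\end{proof}

Next we prove the assertion (ii).
Choose a prime number $D$ which is not a square in $k(i)$, where $i^2=-1$.
Write $m=2h+\varepsilon$ with $\varepsilon\in\{0,1\}$.
Over $K=k(x_1,\dots,x_h)$, define the $m$-dimensional form
\begin{equation}\label{eq:q}
q=(1+x_1^2)\qf{1,D}\perp\dots\perp(1+x_h^2)\qf{1,D}\perp\varepsilon\qf{D},
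\end{equation}
where the last summand is absent if $\varepsilon=0$.
The number $D$ is a square in $k_v$, and $(1+x_j^2)\qf{1,1}\simeq\qf{1,1}$.
Hence $q\simeq m\qf{1}$ over $k_v(x_1,\dots,x_h)$,
and the polynomial $q(T)\in k[x_1,\dots,x_h,T]$ is a sum of $m$ squares over every $k_v$.

Suppose that $q(T)$ is a sum of $N$ squares in $K(T)$.
As $K$ is formally real, (c) gives a form $\psi$ over $K$ with $q\perp\psi\simeq N\qf{1}$.
Embed $K$ in $L=k(i)((t_1))\cdots((t_h))$ by $x_j\mapsto i+t_j$.
Then $1+x_j^2=t_j(2i+t_j)$ equals $2it_j$ up to a square in $L$.
Moreover, $N\qf{1}$ is Witt equivalent over $L$ to $\delta\qf{1}$,
where $\delta\in\{0,1\}$ is the parity of $N$.
Thus $\psi$ is Witt equivalent over $L$ to
$$
\bigl(\delta\qf{1}\perp\varepsilon\qf{-D}\bigr)
\perp(-2it_1)\qf{1,D}\perp\dots\perp(-2it_h)\qf{1,D}.
$$
The forms $\qf{1,D}$ and $\qf{1,-D}$ are anisotropic over $k(i)$.
By repeated use of (d), the displayed form is anisotropic.
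Its dimension is $m+\delta$, so $N-m=\dim\psi\ge m$. This proves (ii).

The assertion (iii) requires a version of Cassels' theorem for pairs of vectors.
It is a standard consequence of (f), and we include the argument.

\begin{lemma}\label{lem:lattice}
Give $\Q(x)^N$ the standard scalar product.
If the Gram matrix of $u,w\in\Q(x)^N$ has entries in $\Q[x]$,
then it is also the Gram matrix of two vectors of $\Q[x]^N$.
\end{lemma}

\begin{proof}
For a common denominator $\Delta$ of $u$ and $w$,
the lattice generated by $u$, $w$ and $\Delta\,\Q[x]^N$ is integral.
It lies in a maximal integral lattice $\mathcal L$.
Let $P\in\Q[x]$ be irreducible, and diagonalize the localization of $\mathcal L$ at $P$.
By maximality it has the shape $\theta_0\perp P\theta_1$ with $\theta_0,\theta_1$ unimodular.
Furthermore, $\theta_1$ is anisotropic modulo $P$:
a primitive vector $y$ with $\theta_1(y)\equiv0$ would allow us to adjoin $y/P$.
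But the reduction of $\theta_1$ represents the second residue of $N\qf{1}$ at $P$, which is zero.
Hence $\theta_1=0$, and $\mathcal L$ is unimodular.
By (f), $\mathcal L$ is extended from a form over $\Q$.
That form becomes isometric to $N\qf{1}$ over $\Q(x)$, so it is isometric to $N\qf{1}$.
\end{proof}

Put $a=1+x^2$ and $f=a(1+7y^2)$.
This is a sum of two squares in $\R[x,y]$, and it is not a square in $\R(x,y)$.
So its real length is $2$, and its rational length is at most $6$ by (i).
Suppose that it is a sum of five squares in $\Q(x,y)$.
By (c) we have $\qf{a,7a}\subset5\qf{1}$ over $\Q(x)$.
Lemma~\ref{lem:lattice} gives $u,w\in\Q[x]^5$ with
$$
u\cdot u=a,\qquad w\cdot w=7a,\qquad u\cdot w=0.
$$
Looking at leading coefficients, we see that $u=u_0+xu_1$ and $w=w_0+xw_1$ with $u_j,w_j\in\Q^5$.
The vectors $u_0,u_1$ are orthonormal, and
$$
w_0\cdot w_0=w_1\cdot w_1=7,\qquad
w_0\cdot w_1=u_0\cdot w_0=u_1\cdot w_1=0,\qquad
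u_0\cdot w_1=-u_1\cdot w_0.
$$
Put $\lambda=u_0\cdot w_1$.
The vectors $w_0+\lambda u_1$ and $w_1-\lambda u_0$ are orthogonal to each other and to $u_0,u_1$.
Both have square $b=7-\lambda^2\ne0$.
Comparing determinants, we find $5\qf{1}\simeq\qf{1,1,b,b,1}$,
and so $\qf{b,b}\simeq\qf{1,1}$ by cancellation.
Then $7=\lambda^2+b$ is a sum of three squares in $\Q$, which is false.
Hence $f$ has rational length $6$.
By the last statement in (c), adding $z^2$ increases both lengths by one.
This proves (iii) and completes the proof of Theorem~\ref{thm:main}.

\begin{proof}[Proof of Corollary~\ref{cor:level}]
Apply Theorem~\ref{thm:main}~(i) to $f=-1$ and $m=s$.
For $s\ge4$ it gives the bound $2s$.
For $s=2$ it gives the bound $6$, and hence $4$ by (a).

For the sharpness, take $D$ as above and let $F$ be the function field of the quadric defined by
$\psi=(2s-1)\qf{1}\perp\qf{D}$.
Over $k_v$ we have $\psi\simeq2s\qf{1}$.
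So the field $F_v$ has level smaller than $2s$, and hence at most $s$.
If $F$ had level at most $s$, the anisotropic form $2s\qf{1}$ over $k$ would become hyperbolic over $F$.
By (c) it would then be similar to $\psi$.
This is impossible, because the two forms have the same even dimension and different determinants.
\end{proof}

\begin{remark}
When $q$ has dimension exactly $m=\ell_\infty(q)$, Lemma~\ref{lem:forms} can be improved to
$\ell_F(q)\le m+4\lceil m/4\rceil$.
Indeed, Lemma~\ref{lem:norm} applies to $q\perp m\qf{-1}$ and gives
$q\perp eq\simeq m\qf{1}\perp m\qf{e}$,
while $4\qf{e}\simeq4\qf{1}$ by (a) and (e).
The forms (\ref{eq:q}) show that this bound is sharp whenever $4$ divides $m$.
We do not know whether the same bound holds for $\Lambda(m)$.
\end{remark}

\end{document}
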